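\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\rb}{\overline{\rho}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}

\title{A short proof of modularity for elliptic curves\\ over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof, free of machine computation, of Le Hung's 2013 theorems on non-modular $j$-invariants and on modularity over real quadratic fields. We use a recent prime switch due to OpenAI, in a form that needs only smooth curves and no local conditions. The argument applies to every elliptic curve over every totally real field.
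\end{abstract}

\tableofcontents

\section{Introduction}

An elliptic curve $E$ over a totally real field $F$ is \emph{modular} if there is a cuspidal Hilbert eigenform $g$ of parallel weight $2$ with
\[ \rho_{E,l}\simeq\rho_{g,l}, \]
where $\rho_{E,l}$ is the representation of $G_F$ on the $l$-adic Tate module. For $F=\QQ$ this always holds, by \cite{Wil95,TW95,BCDT}. Over larger fields, Le Hung \cite{LH13} proved the following two results.

\begin{thmx}\label{A}
Fix a totally real field $F$. As $F'$ runs over the totally real extensions of $F$ with $[F':F]\le 2$, the non-modular elliptic curves over the fields $F'$ fall into finitely many $\overline F$-isomorphism classes.
\end{thmx}

\begin{thmx}\label{B}
Every elliptic curve over a real quadratic field unramified at $5$ and $7$ is modular.
\end{thmx}

In \cite{LH13}, a non-modular curve is shown to have small Galois image modulo $3$, $5$ and $7$, and so to give a point on one of a list of modular curves. Theorem \ref{A} then comes from gonality bounds and Faltings' theorem on subvarieties of abelian varieties. Theorem \ref{B} comes from a machine determination of quadratic points. The same strategy has since covered all real quadratic fields \cite{FLS} and totally real cubic fields \cite{DNS}. With lifting theorems for residually dihedral representations, Theorem \ref{B} can also be reduced to the single curve $X_0(35)$, see \cite{Tho16,Yos16}.

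We obtain both theorems at once, by showing that there are no exceptions to look for.

\begin{thmx}[see Theorem \ref{main}]\label{C}
Every elliptic curve over a totally real field is modular.
\end{thmx}

The closest earlier work that we have seen is OpenAI's proof of modularity over imaginary quadratic fields \cite{OAI}, whose method we follow. We do not claim the statement of Theorem \ref{C} as new: a very recent article of Le Hung on modularity of elliptic curves over totally real fields is reported in \cite[Remark 1.1]{MPV}. We have not seen that article. It may overlap with this one, and the comparisons made here do not extend to it.

The proof has three steps.
\begin{itemize}
\item Choose a large prime $p$. A point $Q$ of $E$ determines a cyclic cover of $E$ of degree $3p$. Its Jacobian gives a two-dimensional compatible system $\rho_\chi$ for each character $\chi$ of the covering group.
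\item Choose $Q$ by Hilbert's irreducibility theorem, so that three of the residual representations are irreducible.
\item For characters $\eta$ and $\psi$ of orders $3$ and $p$, carry modularity along the solid arrows in the square of congruences
\[
\xymatrix@C=5em{
\rho_{\eta\psi}\ar[r]^{\text{mod }3} & \rho_{\psi}\ar[d]^{\text{mod }p}\\
\rho_{\eta}\ar[u]^{\text{mod }p}\ar@{.}[r]_{\text{mod }3} & \rho_1=\rho_E .}
\]
The starting point $\rho_\eta$ belongs to an elliptic curve to which Wiles' $3$--$5$ switch applies. The dotted side, where the residual image may be small, is never used.
\end{itemize}

The covers, this chain of congruences, and the homology basis and monodromy operators of Proposition \ref{top} are all found in \cite{OAI}. Such covers occur earlier in \cite{TTV,Ell}, and Darmon \cite{Dar} proposed passing modularity along congruences of this kind.

In \cite{OAI} the systems $\rho_\chi$ live over a CM field, where the lifting theorem has local and genericity hypotheses. That proof constructs semistable models at two degenerate fibres, compares the reduction types of nearby Jacobians with that of a power of $E$, and specializes on a restriction of scalars. We need none of these steps. One quadratic twist of the Jacobian puts all the $\rho_\chi$ over a totally real field, where the lifting theorem asks for no matching of local behaviour. The geometry that remains is a Dehn twist calculation on a smooth fibre. Compared with \cite{LH13}, we also dispense with the switch at $7$, the theorems of Skinner--Wiles and of Faltings, and the study of quadratic points.

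Section \ref{lifting} states the lifting and descent theorems, and section \ref{switching} recalls the $3$--$5$ switch with its proof. Section \ref{covers} constructs the $\rho_\chi$. Section \ref{proof} proves Theorem \ref{C}, using a topological calculation which is carried out in section \ref{monodromy}.

\section{Modularity lifting}\label{lifting}

For each prime $l$ we fix an isomorphism $\overline\QQ_l\simeq\CC$. Let $L$ be a totally real field. A representation $\rho:G_L\to\GL_2(\overline\QQ_l)$ is \emph{modular} if there is a cuspidal Hilbert eigenform $g$ over $L$, of parallel weight $2$, with $\tr\rho(\Frob_v)=a_v(g)$ for almost all $v$. A representation $G_L\to\GL_2(\overline\FF_l)$ is \emph{modular} if, up to semisimplification, it is the reduction of a modular one. We call it \emph{large} if its restriction to $G_{L(\zeta_l)}$ is irreducible over $\overline\FF_l$.

We use arithmetic Frobenius elements and give the cyclotomic character Hodge--Tate weight $1$. Our representations are thus dual to those in the two references below. The first result builds on work of Kisin \cite{Kis} and others.

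\begin{thm}[{\cite[Theorem 1.1]{KT}}]\label{MLT}
Let $L$ be totally real, let $l$ be an odd prime, and let $\rho:G_L\to\GL_2(\overline\QQ_l)$ be continuous. Suppose that
\begin{itemize}
\item $\rho$ is unramified outside a finite set of places;
\item $\rho$ is de Rham at the places above $l$, with Hodge--Tate weights $\{0,1\}$ for every embedding $L\hookrightarrow\overline\QQ_l$;
\item $\rb$ is large and modular.
\end{itemize}
Then $\rho$ is modular.
\end{thm}

\begin{thm}[{Langlands \cite{Lan}; see \cite[Lemma 2.2.2]{BLGGT}}]\label{descent}
Let $L/F$ be a solvable Galois extension of totally real fields, and let $E/F$ be an elliptic curve. If $\rho_{E,l}|_{G_L}$ is absolutely irreducible and modular, then $E$ is modular over $F$.
\end{thm}

\section{Residual modularity and prime switching}\label{switching}

Our initial supply of modular forms is the following standard consequence of the Langlands--Tunnell theorem.

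\begin{thm}[{\cite{Lan,Tun}; see \cite[Theorem 6]{FLS}}]\label{LT}
If $A$ is an elliptic curve over a totally real field and $\rb_{A,3}$ is irreducible, then $\rb_{A,3}$ is modular.
\end{thm}

The next statement is the $3$--$5$ switch of Wiles \cite[Chapter 5]{Wil95}, in the form used in \cite{LH13,FLS}.

\begin{prop}\label{35}
An elliptic curve $A$ over a totally real field $L$ is modular if $\rb_{A,5}$ is large.
\end{prop}

\begin{proof}
Elliptic curves $A'$ with a symplectic isomorphism $A'[5]\simeq A[5]$ have a fine moduli space over $L$, which over $\CC$ is $\Gamma(5)\backslash\mathbb H$. It has genus $0$ and an $L$-point given by $A$, so it is open in $\mathbb P^1_L$. The geometric monodromy on the $3$-torsion of the universal curve is the image of $\Gamma(5)$ in $\SL_2(\FF_3)$, which is the whole group.

Lemma \ref{hilbert} below, applied to a coordinate on $\mathbb P^1_L$, gives $A'/L$ with $A'[5]\simeq A[5]$ and $\rb_{A',3}$ large. By Theorems \ref{LT} and \ref{MLT}, $A'$ is modular. Hence $\rb_{A,5}$ is modular, and Theorem \ref{MLT} applies to $\rho_{A,5}$.
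\end{proof}

\begin{lem}\label{hilbert}
Let $B$ be a smooth geometrically connected curve over a number field $K$, and let $x$ be a non-constant rational function on $B$. Let $r_i:\pi_1(B)\to\GL_2(\overline\FF_{l_i})$ be finitely many continuous representations, each irreducible on $\pi_1(B_{\overline K})$. Then there are points $Q\in B(\overline K)$, with $x(Q)$ an arbitrarily large positive integer, such that the specialization of each $r_i$ at $Q$ is irreducible on $G_{K(Q)(\zeta_{l_i})}$.
\end{lem}

\begin{proof}
Let $G$ be the finite image of $\pi_1(B)$ under the product of the $r_i$ and the mod $l_i$ cyclotomic characters. Let $Y\to B$ be the corresponding connected $G$-cover. Apply Hilbert's irreducibility theorem \cite[Chapter 3]{Ser92} to the finite extension $K(Y)/K(x)$. It gives infinitely many positive integers $m$ for which the fibre of $Y$ over $x=m$ is a single closed point. If $x(Q)=m$, the fibre of $Y$ over $Q$ is then connected, so $G_{K(Q)}$ surjects onto $G$. The cyclotomic characters are trivial on $\pi_1(B_{\overline K})$. Therefore $r_i(G_{K(Q)(\zeta_{l_i})})$ contains $r_i(\pi_1(B_{\overline K}))$.
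\end{proof}

\section{Cyclic covers of an elliptic curve}\label{covers}

Let $N\ge3$ be odd, let $K\subset\CC$ be a totally real field containing $\zeta_N+\zeta_N^{-1}$, and let $E/K$ be an elliptic curve with origin $O$. Put $B=E\setminus E[2N]$. For $Q\in B$ write $P=NQ$, and consider the divisor
\[ (P)-(-P)-N(Q)+N(-Q). \]
It has degree $0$ and sum $O$, and its support avoids $O$. So it is the divisor of a unique function $f_Q$ with $f_Q(O)=1$. The same reasoning applies to the tautological section of $E\times B\to B$, so the $f_Q$ form one rational function $f$ on $E\times B$. Comparing divisors and values at $O$ gives $f_Q(-w)=f_Q(w)^{-1}$.

Let $C$ be the normalization of $E\times B$ in the extension
\[ z^N=f_Q(w). \]
The sections $P$ and $-P$ are disjoint. Locally and up to $N$th powers, $f$ is a unit away from them, and near each of them one of $f^{\pm1}$ is a local equation for it. Thus $C\to B$ is smooth and proper. Each fibre $C_Q$ is a cyclic cover of $E$, totally ramified at $\pm P$ and unramified elsewhere. By Riemann--Hurwitz it has genus $N$.

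Let $\Gamma$ be the group of automorphisms $z\mapsto\zeta z$ with $\zeta^N=1$. These are defined over $K(\zeta_N)$. There is also an involution
\[ \tau(w,z)=(-w,z^{-1}), \]
defined over $K$, with $\tau\gamma\tau=\gamma^{-1}$ for $\gamma\in\Gamma$. We let automorphisms act on Jacobians by pushforward.

\emph{Define $J\to B$ to be the twist of the abelian scheme $\Jac(C/B)$ by the involution $-\tau$ along the quadratic extension $K(\zeta_N)/K$.} The non-trivial element of $\mathrm{Gal}(K(\zeta_N)/K)$ inverts $\Gamma$, and so does conjugation by $-\tau$. Hence the action of $\Gamma$ on $J$ is defined over $K$. So is the action of $\tau$. The pushforward $\Jac(C/B)\to E\times B$ is invariant under $-\tau$ and $\Gamma$, so it gives a $\Gamma$-invariant homomorphism $J\to E\times B$ over $K$.

We need the following facts about the complex fibres. They are proved in section \ref{monodromy}.

\begin{prop}\label{top}
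There are a point $Q_0\in B(\CC)$ and classes $\tilde a,\tilde b\in H_1(C_{Q_0},\ZZ)$ with these properties.
\begin{enumerate}
\item They form a basis of $H_1(C_{Q_0},\ZZ)$ over the group ring $\ZZ[\Gamma]$, and their images form a basis of $H_1(E(\CC),\ZZ)$.
\item In this basis the monodromy group of $\pi_1(B(\CC),Q_0)$ contains
\[
\begin{pmatrix}1&\nu\\0&1\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}1&0\\ \nu&1\end{pmatrix},
\qquad \nu=(1-\xi)(1-\xi^{-1}),
\]
where $\xi$ is a generator of $\Gamma$.
\end{enumerate}
\end{prop}

The twist is trivial over $\CC$, so $T_lJ$ is free of rank $2$ over $\ZZ_l[\Gamma]$ for every $l$, including those dividing $N$. We obtain a representation $\pi_1(B)\to\GL_2(\ZZ_l[\Gamma])$. Applying a character $\chi:\Gamma\to\CC^\times\simeq\overline\QQ_l^\times$ to its entries gives
\[ \rho_{\chi,l}:\pi_1(B)\to\GL_2(\overline\ZZ_l). \]
We use the same symbol for its specialization at a point of $B$.

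\begin{prop}\label{systems}
These representations have the following properties.
\begin{enumerate}
\item $\rho_{1,l}\simeq\rho_{E,l}$.
\item If $\chi'/\chi$ has $l$-power order, then $\rb_{\chi',l}=\rb_{\chi,l}$.
\item If $\chi\neq1$ has order prime to $l$, then $\rb_{\chi,l}$ is irreducible on $\pi_1(B_{\overline K})$.
\end{enumerate}
After specializing at $Q\in B(L)$, with $L/K$ finite and totally real, we also have:
\begin{enumerate}
\setcounter{enumi}{3}
\item Each $\rho_{\chi,l}$ satisfies the first two hypotheses of Theorem \ref{MLT}. If it is modular for one $l$, it is modular for all $l$.
\item If $\eta$ has order $3$, there is an elliptic curve $A/L$ with $\rho_{A,l}\simeq\rho_{\eta,l}$ over $\overline\QQ_l$ for all $l$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Proposition \ref{top}(1), the map $J\to E\times B$ identifies the $\Gamma$-coinvariants of $T_lJ$ with $T_lE$.

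(2) The two characters have the same reduction to $\overline\FF_l^\times$.

(3) The root of unity $\chi(\xi)$ does not reduce to $1$, so $\chi(\nu)$ is non-zero in $\overline\FF_l$. Each matrix in Proposition \ref{top}(2) then preserves exactly one line, and the two lines differ.

(4) Over $\overline\QQ_l$, the representation $\rho_{\chi,l}$ is the $\chi$-eigenspace $V_\chi$ of $T_lJ_Q\otimes\overline\QQ_l$. It is therefore unramified almost everywhere and de Rham, with Hodge--Tate weights in $\{0,1\}$. By the Hodge--Tate decomposition for abelian varieties, the multiplicity of the weight $1$ at an embedding $L\hookrightarrow\overline\QQ_l$ is the multiplicity of $\chi$ in $\Lie(J_Q)\otimes_L\overline\QQ_l$.

Extend $K\subset\CC$ to $L$, and let $m(\chi)$ be the multiplicity of $\chi$ in $\Lie(J_Q)\otimes_L\CC$. The Hodge decomposition of $H_1(C_Q,\CC)\simeq\CC[\Gamma]^2$ gives $m(\chi)+m(\chi^{-1})=2$. The involution $\tau$ gives $m(\chi)=m(\chi^{-1})$. So $\Lie(J_Q)$ is the regular representation of $\Gamma$ over $L$, and the weights are $\{0,1\}$ at every embedding.

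Finally, at a place $v\nmid l$ of good reduction,
\[
\tr\rho_{\chi,l}(\Frob_v)=\frac1N\sum_{\gamma\in\Gamma}\chi(\gamma)^{-1}\tr(\gamma\,\Frob_v\mid T_lJ_Q).
\]
The traces on the right are traces of endomorphisms of the reduction of $J_Q$. They are integers independent of $l$, so modularity is independent of $l$.

(5) Put $e=\sum_\gamma(\eta(\gamma)+\eta(\gamma)^{-1})\gamma\in\ZZ[\Gamma]$, so that $e/N$ is the projector onto $V_\eta\oplus V_{\eta^{-1}}$. Let $A$ be the image of the endomorphism $(1+\tau)e$ of $J_Q$. Since $\tau$ commutes with $G_L$ and exchanges the two summands,
\[ T_lA\otimes\overline\QQ_l=(V_\eta\oplus V_{\eta^{-1}})^{\tau=1}\simeq V_\eta. \]
In particular $A$ has dimension $1$.
\end{proof}

\section{Modularity over totally real fields}\label{proof}

\begin{thm}\label{main}
Let $F$ be a totally real field. Every elliptic curve $E/F$ is modular.
\end{thm}

\begin{proof}
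If $E$ has complex multiplication over $\overline F$, then $\rho_{E,l}$ is induced from an algebraic Hecke character of a CM quadratic extension of $F$. It is modular by automorphic induction \cite[\S12]{JL}.

Otherwise $\rb_{E,p}$ is surjective onto $\GL_2(\FF_p)$ for all large primes $p$, by Serre's theorem \cite{Ser72}. Fix such a $p>5$. Apply section \ref{covers} with
\[ N=3p,\qquad K=F(\zeta_N+\zeta_N^{-1}), \]
and choose characters $\eta$ and $\psi$ of $\Gamma$ of orders $3$ and $p$.

Write $E$ as $y^2=h(x)$ with $h$ a monic cubic. By Proposition \ref{systems}(3), Lemma \ref{hilbert} applies to the function $x$ on $B$ and the three representations
\begin{equation}\label{three}
\rb_{\eta,5},\qquad \rb_{\eta,p},\qquad \rb_{\psi,3}.
\end{equation}
Take a point $Q$ given by the lemma, with $m=x(Q)$ so large that $h(m)$ is totally positive. Then $L=K(Q)=K(\sqrt{h(m)})$ is totally real. We specialize everything at $Q$, so that the representations \eqref{three} of $G_L$ are large.

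The representation $\rb_{E,p}|_{G_L}$ is large as well. Indeed, $L(\zeta_p)$ is reached from $F$ by a tower of abelian extensions, and $\SL_2(\FF_p)$ is perfect, so $\rb_{E,p}(G_{L(\zeta_p)})$ contains $\SL_2(\FF_p)$.

By Proposition \ref{systems}(4) we may speak of the modularity of $\rho_\chi$ without naming $l$. We now go round the square, using the congruences of Proposition \ref{systems}(2).
\begin{itemize}
\item The elliptic curve $A$ of Proposition \ref{systems}(5) has $\rb_{A,5}$ large. By Proposition \ref{35}, $\rho_\eta$ is modular.
\item Hence $\rb_{\eta\psi,p}=\rb_{\eta,p}$ is large and modular. By Theorem \ref{MLT}, $\rho_{\eta\psi}$ is modular.
\item Hence $\rb_{\psi,3}=\rb_{\eta\psi,3}$ is large and modular. By Theorem \ref{MLT}, $\rho_\psi$ is modular.
\item Hence $\rb_{E,p}|_{G_L}\simeq\rb_{1,p}=\rb_{\psi,p}$ is large and modular. By Theorem \ref{MLT}, $E$ is modular over $L$.
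\end{itemize}
Theorem \ref{descent}, applied to $L/K$ and then to $K/F$, shows that $E$ is modular over $F$.
\end{proof}

This proves Theorem \ref{C}. Theorem \ref{B} is a special case, and Theorem \ref{A} holds with an empty set of exceptions.

\section{Monodromy of the cyclic covers}\label{monodromy}

It remains to prove Proposition \ref{top}. Write $E(\CC)=\CC/\Lambda$ with $\Lambda=\ZZ\omega_1+\ZZ\omega_2$. Let $a$ and $b$ be the images of the lines $\omega_2/2+\mathbb R\omega_1$ and $\omega_1/2+\mathbb R\omega_2$. These circles avoid $O$, meet once transversally, and form a basis of $H_1(E(\CC),\ZZ)$.

\subsection{A basis of homology}

Let $q\in\CC$ represent $Q$. In terms of the Weierstrass $\sigma$-function,
\[
f_Q(w)=\frac{\sigma(w-Nq)\,\sigma(w+q)^N}{\sigma(w+Nq)\,\sigma(w-q)^N}.
\]
Indeed, the right side is elliptic with the required divisor, and it equals $1$ at $w=0$ because $\sigma$ is an odd function and $N$ is odd. As $q\to0$ it tends to $1$ uniformly on $a\cup b$.

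Put $P_0=\delta(\omega_1+\omega_2)$ and let $Q_0$ be the class of $P_0/N$. We take $0<\delta<1/4$ so small that $|f_{Q_0}-1|<1$ on $a\cup b$. The principal branch of $f_{Q_0}^{1/N}$ then lifts $a\cup b$ to a pair of circles $\tilde a\cup\tilde b$ in $C_{Q_0}$, meeting once. The $N$ translates of this pair under $\Gamma$ are disjoint. So the $2N$ classes $\gamma\tilde a,\gamma\tilde b$ have the standard symplectic intersection matrix. This matrix is unimodular and $C_{Q_0}$ has genus $N$, so they are a $\ZZ$-basis of $H_1(C_{Q_0},\ZZ)$. This proves (1).

\subsection{Two Dehn twists}

Let $\xi\in\Gamma$ be the local monodromy of the cover at $P_0$. It generates $\Gamma$, and the local monodromy at $-P_0$ is $\xi^{-1}$.

The segment from $P_0$ to $\omega_1-P_0$ projects to an embedded arc $I$ joining the two branch points. This arc avoids $O$ and $a$. It crosses $b$ once, at its midpoint $\omega_1/2$, which is its only $2$-torsion point. Let $D$ be a thin disc around $I$ that is stable under $-1$, avoids $O$ and $a$, and meets $b$ in a single arc. Put $c=\partial D$. As $D$ contains both branch points, $c$ lifts to $N$ disjoint circles $\gamma\tilde c$.

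Move $P\in\CC$ from $P_0$ along the segment until it is close to $\omega_1/2$, then once around $\omega_1/2$, and then back. Throughout, $2P\notin\Lambda$, so $Q=P/N$ traces a loop in $B(\CC)$. Along this loop the branch points $\pm P$ stay in $D$ and make one full turn about each other. Their motion extends to an isotopy of $E(\CC)$ supported in $D$. The final map of the isotopy is, as a mapping class relative to $\pm P_0$, a Dehn twist about $c$.

Lifting the isotopy to the covers $C_Q$ gives the monodromy of the loop. This lift fixes the fibre above $O$ pointwise, because $f_Q(O)=1$ for all $Q$. It is therefore the product of the Dehn twists about the circles $\gamma\tilde c$, and it acts on homology by
\begin{equation}\label{twist}
u\longmapsto u\pm\sum_{\gamma\in\Gamma}(u\cdot\gamma\tilde c)\,\gamma\tilde c .
\end{equation}

We find the class of $\tilde c$ from its intersections with the basis. It meets no lift of $a$. The circle $c$ crosses $b$ twice, with opposite signs. Either half of $c$, together with the arc $b\cap D$, encloses exactly one branch point. So the two crossings of $\tilde c$ lie on lifts of $b$ that differ by $\xi$, and we may choose $\tilde c$ so that these lifts are $\tilde b$ and $\xi\tilde b$. It follows that
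\[ [\tilde c]=\pm(1-\xi)\tilde a . \]
Thus \eqref{twist} fixes $\tilde a$. For $u=\tilde b$, only $\gamma=1$ and $\gamma=\xi^{-1}$ contribute, with opposite signs, and so
\[ \tilde b\longmapsto\tilde b\pm(1-\xi^{-1})(1-\xi)\tilde a . \]
After reversing the loop if necessary, this is the first matrix in (2). Exchanging $\omega_1$ and $\omega_2$ leaves $Q_0$ unchanged and exchanges $\tilde a$ and $\tilde b$, which gives the second matrix. This completes the proof of Proposition \ref{top}. \qed

\end{document}
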